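\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,url}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\le{\leqslant}\def\ge{\geqslant}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\T{\mathsf T}\def\e{\mathbf e}\def\eps{\varepsilon}
\def\vx{\mathbf x}\def\vy{\mathbf y}\def\vz{\mathbf z}\def\va{\mathbf a}\def\vk{\mathbf k}
\def\bxi{\boldsymbol\xi}
\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cX{\mathcal X}
\def\fD{\mathfrak D}\def\fS{\mathfrak S}\def\fJ{\mathfrak J}

\title[Dimension and structure of large Weyl sums]
{Exact Hausdorff dimension and structure of large Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cE_{d,\alpha}$ be the set of coefficient vectors whose Weyl sums of degree $d\ge3$ and length $N$ reach $N^\alpha$ infinitely often. For every $1/2<\alpha<1$ we give new upper and lower bounds for its Hausdorff dimension, which differ by a factor less than $2$. For $\alpha>1-\sigma_d$ we find the dimension exactly. Here $\sigma_3=1/4$ and $\sigma_d=(2+o(1))/d^2$ as $d\to\infty$. The lower bound disproves a conjecture of Chen, Kerr, Maynard and Shparlinski for all $d\ge4$. The range of the exact formula comes from an inverse theorem which asymptotically doubles the exponent $1/(d(d-1))$ in the Weyl--Vinogradov inequality.
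\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

Write $\T_d=(\R/\Z)^d$, $\e(z)=\exp(2\pi iz)$ and $s(d)=d(d+1)/2$. To a point $\vx\in\T_d$ we attach the polynomial $f_\vx(n)=x_1n+\ldots+x_dn^d$ and the \emph{Weyl sums}
$$
S_d(\vx;N)=\sum_{n=1}^N\e(f_\vx(n)).
$$
For $1/2<\alpha<1$ the exceptional set
$$
\cE_{d,\alpha}=\{\vx\in\T_d:~|S_d(\vx;N)|\ge N^\alpha\text{ for infinitely many }N\in\N\}
$$
is Lebesgue null~\cite{ChSh1}, and one asks for its Hausdorff dimension. Chen and Shparlinski gave a positive lower bound, of order $(1-\alpha)/d$, in~\cite{ChSh1}. In~\cite[Theorem~1.1]{ChSh2} they proved that
\begin{equation}\label{eq:CS}
\dim\cE_{d,\alpha}\le\mathfrak u(d,\alpha)=\min_{h=1,\ldots,d}\frac{(2s(d)+d)(1-\alpha)+s(h-1)}{h+1-\alpha}.
\end{equation}

The later results, and ours, can all be expressed through the strictly increasing function
$$
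\fD_d(\gamma)=\min_{h=1,\ldots,d}\frac{\gamma+s(h-1)}{h}.
$$
The heuristics of Chen, Kerr, Maynard and Shparlinski~\cite[Section~8]{CKMS} lead to the conjecture, recorded as~\cite[Conjecture~1.2]{BCS1}, that
\begin{equation}\label{eq:CKMS}
\dim\cE_{d,\alpha}=\fD_d\bigl((2d+2)(1-\alpha)\bigr),\qquad 1/2<\alpha<1.
\end{equation}
Baker, Chen and Shparlinski~\cite[Theorems~2.1 and~2.2]{BCS1} proved~\eqref{eq:CKMS} for $d=2$. For $d\ge3$ they obtained
\begin{equation}\label{eq:BCS}
\dim\cE_{d,\alpha}\le\fD_d\bigl((d^2+1)(1-\alpha)\bigr)
\quad\text{if}\quad 1-\alpha<\max\left\{\frac1{2^{d-1}},\frac1{2d(d-1)}\right\}.
\end{equation}
This range is that of Baker's inverse theorem for large Weyl sums, in which Hu~\cite{Hu} has recently replaced $2d(d-1)$ by $d(d-1)$. To our knowledge, $\dim\cE_{d,\alpha}$ has not been determined for any $d\ge3$ and $1/2<\alpha<1$.

\subsection{Main results}

We begin with bounds for the whole range.

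\begin{theorem}\label{thm:bounds}
For any $d\ge3$ and $1/2<\alpha<1$ we have
$$
\fD_d\bigl((s(d)+2)(1-\alpha)\bigr)\le\dim\cE_{d,\alpha}\le\fD_d\bigl(2s(d)(1-\alpha)\bigr).
$$
\end{theorem}

The upper bound is less than $d$, as one sees from $h=d$. Each fraction in~\eqref{eq:CS} is a weighted mean of $d$ and the corresponding fraction in our upper bound. Hence our bound is always strictly smaller than $\mathfrak u(d,\alpha)$. The ratio of our two bounds is less than $2$. For fixed $\alpha$ and $d\to\infty$ they are asymptotic to $d\sqrt{1-\alpha}$ and $d\sqrt{2(1-\alpha)}$.

Our main result is that the lower bound is the true value when $\alpha$ is large. Put
$$
\sigma_d=\max\left\{\frac1{2^{d-1}},\ \frac1{d(d-1)},\ \frac{1-10/\lfloor d^{2/3}\rfloor}{s(d)+2}\right\}.
$$
The third entry is the largest for $d\ge97$, and $\sigma_d=(2+O(d^{-2/3}))/d^2$.

\begin{theorem}\label{thm:exact}
For any $d\ge3$ and $1-\sigma_d<\alpha<1$ we have
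$$
\dim\cE_{d,\alpha}=\fD_d\bigl((s(d)+2)(1-\alpha)\bigr).
$$
\end{theorem}

This improves~\eqref{eq:BCS} for every $d\ge3$, in a range which is asymptotically four times as long. For $d\ge6$ the value in Theorem~\ref{thm:exact} is simply $(s(d)+2)(1-\alpha)$. Since $s(d)+2$ equals $2d+2$ for $d=3$ and exceeds it for $d\ge4$, we obtain two consequences.

\begin{cor}
For $d=3$ and $3/4<\alpha<1$ the formula~\eqref{eq:CKMS} holds, that is,
$$
\dim\cE_{3,\alpha}=\min\{8(1-\alpha),\,9/2-4\alpha\}.
$$
\end{cor}

\begin{cor}
The formula~\eqref{eq:CKMS} fails for every $d\ge4$ and every $1/2<\alpha<1$.
\end{cor}

The range of Theorem~\ref{thm:exact} comes from the following inverse theorem, in which $\|z\|$ is the distance from $z$ to $\Z$.

\begin{theorem}\label{thm:inverse}
Fix $d\ge3$ and $0<\theta<\sigma_d$. If $N$ is large and $|S_d(\vx;N)|\ge N^{1-\theta}$, then there is a positive integer $r\le N^{d\theta+o(1)}$ with
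$$
\|rx_j\|\le N^{d\theta-j+o(1)},\qquad j=1,\ldots,d.
$$
\end{theorem}

For $\theta<2^{1-d}$ this is due to Baker~\cite{Baker}, see~\cite[Lemma~2.6]{BCS2}, and for $\theta<1/(d(d-1))$ it is due to Hu~\cite{Hu}. The third entry of $\sigma_d$ is the new part.

\begin{cor}\label{cor:weyl}
Let $d\ge3$ and $2\le j\le d$. Suppose that $|x_j-a/q|\le q^{-2}$, where $\gcd(a,q)=1$ and $N\le q\le N^{j-1}$. Then $|S_d(\vx;N)|\le N^{1-\sigma_d+o(1)}$.
\end{cor}

Indeed, otherwise Theorem~\ref{thm:inverse} gives $r=o(N)$ and $b\in\Z$ with $|rx_j-b|=o(N^{1-j})$. Then $|ra-bq|<1$, so $q\mid r$, which is impossible. For large $d$, the best exponent that we have found in the literature under these hypotheses is $1/(d(d-1))$; see~\cite[Theorem~5]{Bourgain} and the account in~\cite{Hu}.

We expect the formula of Theorem~\ref{thm:exact} to hold for all $1/2<\alpha<1$. We do not prove this: for $\alpha\le1-\sigma_d$ we have only Theorem~\ref{thm:bounds}. Our argument plays the roughly $N^2$ arithmetic progressions in $[1,N]$ against the $N^{2s(d)\theta}$ boxes which carry the large values. It therefore cannot pass $\theta=1/s(d)$, a limit which $\sigma_d$ attains asymptotically.

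\section{Preliminaries}

\subsection{Notation and conventions}

From now on $d\ge3$, $s=s(d)$ and $N$ is large. Implied constants and $o(1)$ terms may depend on $d$ and on fixed parameters such as $\alpha,\theta,\eps$, but never on $\vx$. For vectors, $|\cdot|$ is the maximum norm.

An \emph{$N$-box} in $\T_k$ is a translate of $\prod_{j\le k}[0,N^{-j}]$. A set is \emph{$N$-separated} if any two of its points $\vx\ne\vy$ satisfy $\|x_j-y_j\|>N^{-j}$ for some $j$.

For a polynomial $f$ of degree at most $d$ we put $f^{[i]}=f^{(i)}/i!$, so that $f(m+n)=\sum_if^{[i]}(m)n^i$. By the binomial theorem, for integers $m\ll N$,
\begin{equation}\label{eq:shift}
\|f^{[i]}(0)\|\le\eta N^{-i}\quad(i\ge j)\qquad\Longrightarrow\qquad
\|f^{[i]}(m)\|\ll\eta N^{-i}\quad(i\ge j).
\end{equation}
The same holds for real $m\ll N$, with $|\cdot|$ in place of $\|\cdot\|$.

We also need to recover a polynomial from its difference; compare~\cite[Section~5.3]{Hu}.

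\begin{lemma}\label{lem:diff}
There are integers $C\ge1$ and $b_{i,l}$, depending only on $d$, such that if $F(n)=\sum_{i\le d}a_in^i$ and $F(n+h)-F(n)=\sum_lc_ln^l$, then
$$
Cha_i=\sum_{l=i-1}^{d-1}b_{i,l}h^{l-i+1}c_l,\qquad i=1,\ldots,d.
$$
\end{lemma}

\begin{proof}
Invert the triangular system $h^lc_l=\sum_{i>l}\binom ilh^ia_i$, $0\le l<d$, clear denominators and cancel $h^{i-1}$.
\end{proof}

\subsection{Mean value theorems}

The Vinogradov mean value theorem, classical for $k\le2$ and proved in~\cite{Wool2,BDG} for $k\ge3$, states that
\begin{equation}\label{eq:VMVT}
\int_{\T_k}|S_k(\vx;N)|^{2s(k)}\,d\vx\le N^{s(k)+o(1)}.
\end{equation}
Expanding the power shows that the bound persists if weights $|w_n|\le1$ are inserted in the sum.

For $r\in\N$, $\va\in\Z^d$ and $\bxi\in\R^d$ put
$$
\fS(r,\va)=\frac1r\sum_{n=1}^r\e(f_\va(n)/r),\qquad \fJ(\bxi)=\int_0^1\e(f_{\bxi}(z))\,dz.
$$
By~\cite[Theorems~7.1 and~7.3]{Vau}, if $\gcd(r,a_1,\ldots,a_d)=1$ then
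\begin{equation}\label{eq:Hua}
\fS(r,\va)\ll r^{-1/d+\eps},\qquad \fJ(\bxi)\ll(1+|\bxi|)^{-1/d}.
\end{equation}
We also use the convergence exponents in Tarry's problem, found by Hua for the series and by Arkhipov, Chubarikov and Karatsuba for the integral~\cite[Theorems~2.4 and~1.3]{ACK}. For $d\ge3$ and $\gamma>s+2$ they give
\begin{equation}\label{eq:Tarry}
\sum_{r=1}^\infty\ \sum_{\substack{\va\bmod r\\ \gcd(r,a_1,\ldots,a_d)=1}}|\fS(r,\va)|^\gamma<\infty,
\qquad \int_{\R^d}|\fJ(\bxi)|^\gamma\,d\bxi<\infty.
\end{equation}

\subsection{Completion method}

Let $\kappa(t)=\min\{N,\|t\|^{-1}\}$, so that $\int_0^1\kappa(t)\,dt\ll\log N$. By orthogonality, for every interval $I\subseteq[1,N]$ and all complex numbers $z_n$,
\begin{equation}\label{eq:compl}
\Bigl|\sum_{n\in I}z_n\Bigr|\le\int_0^1\Bigl|\sum_{n=1}^Nz_n\e(tn)\Bigr|\kappa(t)\,dt.
\end{equation}

\subsection{Distribution of large values of exponential sums}

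The next lemma is a standard use of the large sieve. It avoids the loss in the continuity argument of~\cite{ChSh2}; sampling inequalities play the same role in~\cite{CMYZ,Hu}.

\begin{lemma}\label{lem:cover}
Let $1\le k\le d$, $A\ge1$ and $|w_n|\le1$. The set of $\vx\in\T_k$ such that
$$
\Bigl|\sum_{n\in I}w_n\e(f_\vx(n))\Bigr|\ge N/A\quad\text{for some interval }I\subseteq[1,N]
$$
can be covered by $A^{2s(k)}N^{o(1)}$ $N$-boxes.
\end{lemma}

\begin{proof}
It suffices to bound the size of an $N$-separated subset $\cX$, since $2^k$ boxes around each point of a maximal one cover the set. Let $W(\vx)=\sum_{n\le N}w_n\e(f_\vx(n))$. The frequencies of $W^{s(k)}$ lie in $\prod_j[0,s(k)N^j]$. The large sieve~\cite[Lemma~5.3]{Vau} and~\eqref{eq:VMVT} give, uniformly in $t$,
$$
\sum_{\vx\in\cX}|W(x_1+t,x_2,\ldots,x_k)|^{2s(k)}\ll N^{s(k)}\int_{\T_k}|W(\vx)|^{2s(k)}d\vx\le N^{2s(k)+o(1)}.
$$
By~\eqref{eq:compl} and Minkowski's inequality, $\#\cX\,(N/A)^{2s(k)}\le N^{2s(k)+o(1)}$.
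\end{proof}

\begin{lemma}\label{lem:dim}
Suppose that for all large $N$ the set
$$
\cE(N)=\bigl\{\vx\in\T_d:~\max_{L\le N}|S_d(\vx;L)|\ge N^\alpha/2\bigr\}
$$
can be covered by $N^{\gamma+o(1)}$ $N$-boxes. Then $\dim\cE_{d,\alpha}\le\fD_d(\gamma)$.
\end{lemma}

\begin{proof}
Every point of $\cE_{d,\alpha}$ lies in infinitely many of the sets $\cE(2^i)$. For $1\le h\le d$, an $N$-box is covered by $O(N^{s(h-1)})$ cubes of side $N^{-h}$. The sum of $N^{\gamma+s(h-1)-ht+o(1)}$ over $N=2^i$ converges when $t>(\gamma+s(h-1))/h$. For such $t$ the $t$-dimensional Hausdorff measure of $\cE_{d,\alpha}$ is therefore zero.
\end{proof}

\subsection{Major arcs}

A real polynomial $f$ of degree at most $d$ is called \emph{$N$-major} if there is a positive integer $r\le N$ with
$$
\|rf^{[j]}(0)\|\le N^{1-j}/(4d^2),\qquad j=2,\ldots,d.
$$
The following is a form of Baker's results~\cite[Lemmas~4.4 and~4.6]{Baker}.

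\begin{lemma}\label{lem:major}
Fix $\eps>0$. Suppose that $f_\vx$ is $N$-major and that $|S_d(\vx;N)|\ge N/A$, where $1\le A\le N^{1/d-\eps}$. Then there are $r\in\N$ and $\va\in\Z^d$ with $\gcd(r,a_1,\ldots,a_d)=1$ such that, for $\xi_j=N^j(x_j-a_j/r)$,
\begin{equation}\label{eq:major}
|S_d(\vx;N)|\le2N|\fS(r,\va)\fJ(\bxi)|.
\end{equation}
Moreover, $r\le A^dN^{o(1)}$ and $\|rx_j\|\le A^dN^{-j+o(1)}$ for $j=1,\ldots,d$.
\end{lemma}

\begin{proof}
Take $r\le N$ and $a_2,\ldots,a_d$ with $|rx_j-a_j|\le N^{1-j}/(4d^2)$. We may assume that $\gcd(r,a_2,\ldots,a_d)=1$. Choose $a_1$ with $|rx_1-a_1|\le1/2$. Then $G=f_\vx-f_\va/r$ satisfies $|G'|\le3/(4r)$ on $[0,N]$, and
$$
S_d(\vx;N)=\sum_{-r/2<b\le r/2}\fS\bigl(r,(a_1+b,a_2,\ldots,a_d)\bigr)\sum_{n=1}^N\e(G(n)-bn/r).
$$
Split $[0,N]$ into $O(1)$ intervals on which $G'$ is monotonic. For $b\ne0$ the inner sum is $O(r/|b|)$ by the Kusmin--Landau inequality. For $b=0$ it is $N\fJ(\bxi)+O(1)$ by van der Corput's lemma. Hence~\eqref{eq:Hua} gives
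$$
S_d(\vx;N)=N\fS(r,\va)\fJ(\bxi)+O(N^{1-1/d+\eps/2}),
$$
which implies~\eqref{eq:major}. Using~\eqref{eq:Hua} again, we get $r(1+|\bxi|)\le A^dN^{o(1)}$.
\end{proof}

The case $k=d$, $\ell=1$ of the next lemma, and the idea of its proof, are due to Hu~\cite{Hu}.

\begin{lemma}\label{lem:transl}
Fix $\eps>0$ and $2\le k\le d$. Let $\ell\in\N$ satisfy $\ell x_i\in\Z$ for all $i>k$. If $|S_d(\vx;N)|\ge N/A$ and $\ell A^{k(k-1)}\le N^{1-\eps}$, then $f_\vx$ is $N$-major.
\end{lemma}

\begin{proof}
For integers $0\le v\le N^{1-\eps/2}/\ell$ consider the polynomials $f_\vx(n-\ell v)$. Modulo $1$, their coefficients of degree at least $k$ do not depend on $v$. Each of them has an exponential sum of size at least $N/A$ over a subinterval of $[1,2N]$. Apply Lemma~\ref{lem:cover} in degree $k-1$, with $w_n=\e(\sum_{i\ge k}x_in^i)$. It places their coefficient vectors of degrees $1,\ldots,k-1$ in $A^{k(k-1)}N^{o(1)}$ $N$-boxes.

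Cut each side of each box into $\lceil\log N\rceil$ equal parts. There are at least $N^{\eps/2}A^{k(k-1)}$ values of $v$, so two of them, $v<v'$, fall in the same smaller box. Put $h=\ell(v'-v)$. By~\eqref{eq:shift}, the coefficients of $f_\vx(n+h)-f_\vx(n)$ satisfy $\|c_l\|\ll N^{-l}/\log N$ for $l\ge1$. Lemma~\ref{lem:diff} gives $\|Chx_j\|\ll N^{1-j}/\log N$ for $j\ge2$, and $Ch\le N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:bounds}}

The upper bound follows from Lemma~\ref{lem:cover}, with $k=d$ and $A=2N^{1-\alpha}$, and Lemma~\ref{lem:dim}. For the lower bound we use polynomials which are constant modulo $1$ on a residue class modulo a prime. These are the polynomials responsible for Hua's exponent $s+2$ in~\eqref{eq:Tarry}.

\subsection{An energy criterion}

For $0<t<d$ and a finite real measure $\mu$ on $\T_d$ put
$$
\|\mu\|_t^2=\sum_{\vk\in\Z^d}(1+|\vk|)^{t-d}|\widehat\mu(\vk)|^2.
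$$
We identify a function with the measure of which it is the density. For $\mu\ge0$ this quantity is comparable with the Riesz energy $\iint\operatorname{dist}(\vx,\vy)^{-t}d\mu\,d\mu$, see~\cite{HR}. In particular, a nonzero $\mu\ge0$ with $\|\mu\|_t<\infty$ has support of dimension at least $t$, see~\cite[Theorem~4.13]{Falc}. The following is a variant of a lemma of Persson and Reeve~\cite{PR}.

\begin{lemma}\label{lem:energy}
Let $\varphi_N\ge0$ be smooth functions on $\T_d$ with $\|\varphi_N\|_t\ll1$. Suppose that $\widehat\varphi_N(\mathbf0)\to1$ and $\widehat\varphi_N(\vk)\to0$ for each $\vk\ne\mathbf0$. Then the set of points lying in the supports of infinitely many $\varphi_N$ has dimension at least $t$.
\end{lemma}

\begin{proof}
Let $0<\tau<t$. The hypotheses give $\|\varphi_N-1\|_\tau\to0$. Multiplication by a fixed smooth function is bounded in the Sobolev norm $\|\cdot\|_\tau$. So we can choose $N_1<N_2<\ldots$ inductively such that $\Phi_0=1$ and $\Phi_i=\Phi_{i-1}\varphi_{N_i}$ satisfy $\|\Phi_i-\Phi_{i-1}\|_\tau\le3^{-i}$. The $\Phi_i$ converge weakly to a measure $\mu\ge0$ with $\|\mu-1\|_\tau\le1/2$. This measure is nonzero, and its support lies in that of every $\varphi_{N_i}$. Now let $\tau\to t$.
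\end{proof}

\subsection{Construction of large sums}

Fix $0<\theta<1-\alpha$, so that $\theta<1/2$. Put $P=N^\theta$ and let $\cP$ be the set of primes in $(P,2P]$. For $p\in\cP$ and $0\le m<p$ define the finite group
$$
\Gamma_{p,m}=\{\vz\in\T_d:~p^jf_\vz^{[j]}(m)\in\Z,\ j=1,\ldots,d\}.
$$
The map $\vz\mapsto(f_\vz^{[j]}(m))_{j=1}^d$ is an automorphism of $\T_d$. Hence, for uniformly distributed $\vz\in\Gamma_{p,m}$,
$$
f_\vz(n)\equiv f_\vz(m)+\sum_{j=1}^d\frac{a_j(n-m)^j}{p^j}\pmod1,
$$
where the $a_j$ are independent and uniform modulo $p^j$.

Fix a smooth probability density $\psi$ on $\R^d$ supported in $|\vy|\le1/(10d)$. Choose $p\in\cP$, then $m$, then $\vz\in\Gamma_{p,m}$, each uniformly at random. Independently choose $\vy$ with density $N^s\psi(Ny_1,\ldots,N^dy_d)$. Let $\varphi_N$ be the density of $\vx=\vz+\vy$ on $\T_d$; it is smooth.

\begin{lemma}\label{lem:large}
With probability $1-o(1)$ we have $|S_d(\vx;N)|\ge2N^\alpha$.
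\end{lemma}

\begin{proof}
On the class $n\equiv m\pmod p$ the function $\e(f_\vz(n))$ is constant, and $|f_\vy(n)|\le1/10$ for $n\le N$. So this class contributes a sum of modulus at least $0.8(N/p-1)\ge N/(3P)$.

By orthogonality in $a_d$, the mean square over $\vz$ of the rest of the sum is at most the number of $n,n'\le N$ with
$$
n,n'\not\equiv m\pmod p,\qquad (n-m)^d\equiv(n'-m)^d\pmod{p^d}.
$$
This number is at most $dN(1+N/P^d)$, which is $o(N^2/P^2)$ because $\theta<1/2$ and $d\ge3$. By Chebyshev's inequality, $|S_d(\vx;N)|\ge N/(4P)\ge2N^\alpha$ with probability $1-o(1)$.
\end{proof}

\begin{lemma}\label{lem:fourier}
Let $D=\fD_d((s+2)\theta)$ and $0<t<D$. Then $\|\varphi_N\|_t\ll1$, and $\widehat\varphi_N(\vk)=0$ for $0<|\vk|\le P$.
\end{lemma}

\begin{proof}
The annihilator $\Lambda_{p,m}\subseteq\Z^d$ of $\Gamma_{p,m}$ consists of the vectors $\vk$ with
\begin{equation}\label{eq:dual}
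k_i=\sum_{j=1}^i\binom ijm^{i-j}p^jc_j\quad(i=1,\ldots,d),\qquad c_1,\ldots,c_d\in\Z.
\end{equation}
Let $\omega_p(\vk)$ be the proportion of $m$ with $\vk\in\Lambda_{p,m}$, and let $\omega(\vk)$ be its mean over $p\in\cP$. Then
$$
\widehat\varphi_N(\vk)=\omega(\vk)\,\widehat\psi(k_1/N,\ldots,k_d/N^d).
$$
Since $\Lambda_{p,m}\subseteq p\Z^d$, the second assertion follows. For the same reason, if $\vk\ne\mathbf0$ then at most $\log_2|\vk|$ primes have $\omega_p(\vk)\ne0$.

For $R\ge P$ and $U\ge1$ put $B_i=U\min\{R,N^i\}$. Let $\cB$ be the set of $\vk\ne\mathbf0$ with $|\vk|\le R$ and $|k_i|\le B_i$ for all $i$. In~\eqref{eq:dual} the coordinates $k_1,\ldots,k_{i-1}$ determine $k_i$ modulo $p^i$. Thus
$$
\#(\cB\cap\Lambda_{p,m})\ll\Pi,\qquad\text{where}\quad\Pi=\prod_{i=1}^d(1+B_i/P^i).
$$

Now let $\vk\in\cB\cap\Lambda_{p,m}\cap\Lambda_{p,m'}$ with $m\ne m'$. Then $k_2\equiv2mk_1\equiv2m'k_1\pmod{p^2}$, so $p^2\mid k_1$. Hence $p\mid c_1$, and $p^2$ divides every coordinate of $\vk$. This forces $R\ge p^2$. As $N\ge p^2$, we get $B_1\ge p^2$, so there are only $O(B_1/p^2)$ choices for $k_1$. The triple intersection therefore has $O(\Pi/P)$ elements.

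Summing over $m$ and $m'$ gives $\sum_{\vk\in\cB}\omega_p(\vk)^2\ll\Pi/P$. Write $R=N^\rho$. By the Cauchy inequality and $\#\cP\gg P/\log P$,
\begin{equation}\label{eq:omega}
\sum_{\vk\in\cB}\omega(\vk)^2\ll(\log R)^2P^{-2}\Pi\ll U^d(\log R)^2R^dN^{-\Psi(\rho)},
\end{equation}
where
$$
\Psi(\rho)=2\theta+\sum_{i=1}^d\bigl(\min\{\rho,i\theta\}+\max\{\rho-i,0\}\bigr).
$$

We claim that $\Psi(\rho)\ge D\rho$ for all $\rho>0$. The function
$$
(s+2)\theta+\sum_{i=1}^d\max\{\rho-i,0\}-D\rho
$$
is nonnegative at $\rho=0,1,\ldots,d$ by the definition of $D$. It is linear between these points, and has slope $d-D>0$ beyond them. This proves the claim for $\rho\ge d\theta$.

For $\rho<d\theta$ put $a=\lfloor\rho\rfloor$ and $b=\lfloor\rho/\theta\rfloor\ge2a$. Away from the break points we have
$$
\rho\Psi'(\rho)-\Psi(\rho)=-2\theta-\theta s(b)+s(a)<0,
$$
because $\theta s(b)\ge\rho b/2\ge a^2\ge s(a)$. So $\Psi(\rho)/\rho$ decreases on $(0,d\theta]$, and the claim follows.

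Finally, attach to each $\vk$ with $|\vk|>P$ the least powers of two $R,U\ge1$ such that $|\vk|\le R$ and $|k_i|\le UN^i$ for all $i$. The rapid decay of $\widehat\psi$ gives $|\widehat\varphi_N(\vk)|^2\ll U^{-d-1}\omega(\vk)^2$. Hence, by~\eqref{eq:omega} and the claim,
$$
\|\varphi_N\|_t^2\ll1+\sum_{R,U}U^{-1}R^{t-D}(\log R)^2\ll1.\qedhere
$$
\end{proof}

\subsection{Concluding the proof}

Take a smooth function $\chi:\R\to[0,1]$ which vanishes on $[0,1]$ and equals $1$ on $[4,\infty)$. Put
$$
\varphi_N^*(\vx)=\varphi_N(\vx)\,\chi\bigl(N^{-2\alpha}|S_d(\vx;N)|^2\bigr).
$$
On the support of $\varphi^*_N$ we have $|S_d(\vx;N)|\ge N^\alpha$. Lemma~\ref{lem:large} gives $\varphi_N-\varphi_N^*\to0$ in $L^1$. Since $0\le\varphi_N^*\le\varphi_N$, comparing Riesz energies gives $\|\varphi_N^*\|_t\ll\|\varphi_N\|_t$. By Lemma~\ref{lem:fourier}, we may apply Lemma~\ref{lem:energy} to $\varphi_N^*$ for every $0<t<D$. Thus $\dim\cE_{d,\alpha}\ge\fD_d((s+2)\theta)$, and we let $\theta\to1-\alpha$.

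\section{Proof of Theorem~\ref{thm:exact}}

Only the upper bound remains. We use Theorem~\ref{thm:inverse}, which is proved independently in Section~\ref{sec:inverse}.

Fix $1-\alpha<\theta<\sigma_d$ and $\gamma>s+2$. Let $\widetilde S(\vx)=|S_d(\vx;N)|$ if this is at least $N^{1-\theta}$, and $\widetilde S(\vx)=0$ otherwise. We claim that every $N$-separated set $\cX$ satisfies
\begin{equation}\label{eq:sampling}
\sum_{\vx\in\cX}\widetilde S(\vx)^\gamma\ll N^\gamma.
\end{equation}

If $\widetilde S(\vx)\ne0$, then $f_\vx$ is $N$-major by Theorem~\ref{thm:inverse}, since $d\theta<1$. So~\eqref{eq:major} holds. For fixed $r$ and $\va\bmod r$, the vectors $\bxi$ arising from different $\vx\in\cX$ are at distance at least $1$ from each other. The Fourier transform of $\fJ$ has compact support, so $\fJ=\fJ*g$ for a fixed Schwartz function $g$. By H\"older's inequality,
$$
\sum_{\bxi}|\fJ(\bxi)|^\gamma\ll\int_{\R^d}|\fJ(\vy)|^\gamma\sum_{\bxi}|g(\bxi-\vy)|\,d\vy\ll\int_{\R^d}|\fJ(\vy)|^\gamma\,d\vy.
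$$
Summing over $r$ and $\va$ with the help of~\eqref{eq:Tarry} proves~\eqref{eq:sampling}.

Now let $\cX$ be a maximal $N$-separated subset of $\cE(N)$. For $\vx\in\cX$, the bound~\eqref{eq:compl} gives
$$
\int_0^1\widetilde S(x_1+t,x_2,\ldots,x_d)\kappa(t)\,dt\ge N^\alpha/2-O(N^{1-\theta}\log N)\ge N^\alpha/4.
$$
By Minkowski's inequality and~\eqref{eq:sampling}, $\#\cX\le N^{\gamma(1-\alpha)+o(1)}$. Lemma~\ref{lem:dim} gives $\dim\cE_{d,\alpha}\le\fD_d(\gamma(1-\alpha))$, and we let $\gamma\to s+2$.

\section{Proof of Theorem~\ref{thm:inverse}}\label{sec:inverse}

Put $f=f_\vx$ and $A=N^\theta$. The case $\theta<2^{1-d}$ is Baker's theorem quoted in the introduction. In the other cases, by Lemma~\ref{lem:major}, it suffices to show that $f$ is $N$-major. For $\theta<1/(d(d-1))$ this is Lemma~\ref{lem:transl} with $k=d$ and $\ell=1$. So we assume from now on that
$$
k=\lfloor d^{2/3}\rfloor\ge11,\qquad 0<\theta<\frac{1-10/k}{s+2}.
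$$
In particular, $d\ge37$ and $\theta<2/(d(d+1))$. Put
$$
M=\lceil N^{10/k}\rceil,\qquad K=\frac{N}{4AM}.
$$
For some fixed $\delta>0$ we have
\begin{equation}\label{eq:param}
A^{s+1}\le KN^{-\delta},\qquad KA^d=o(N),\qquad M^k\ge N^{10}.
\end{equation}

The plan is to restrict $f$ to the progressions $m+qu$, $1\le u\le M$, with $m\le N$ and $q\le K$. There are more large restricted sums than boxes in Lemma~\ref{lem:cover}, so many restrictions nearly coincide. These coincidences determine the coefficients of degree above $k$, and Lemma~\ref{lem:transl} then handles the others. Shifting the variable by a product $qu$ is a classical device of Vinogradov and Burgess. For an earlier refinement of the passage from mean values to Weyl sums, see~\cite{Wool1}.

\subsection{Collisions}

Let $q,q'\le K$ be positive integers. A \emph{collision} for $(q,q')$ is a pair of integers $m,m'\in[1,N]$ with
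$$
\|q^if^{[i]}(m)-(q')^if^{[i]}(m')\|\le M^{-i},\qquad i=1,\ldots,d.
$$
Its \emph{type} is the integer $t=q'm-qm'$. We have $|t|\le KN$, and at most $1+N\gcd(q,q')/q$ collisions have a given type. Let $Z(q,q')$ be the number of collisions.

\begin{lemma}\label{lem:coll}
For every set $\cQ'$ of integers in $[1,K]$,
$$
\sum_{q,q'\in\cQ'}Z(q,q')\ge(N\#\cQ')^2A^{-2s-2}N^{o(1)}.
$$
\end{lemma}

\begin{proof}
For $q\le K$ and $u\le M$, the sum $\sum_{m\le N}\e(f(m+qu))$ differs from $S_d(\vx;N)$ by at most $2KM=N/(2A)$. Summing over $u$, we see that for each $q$ at least $N/(4A)$ values of $m$ satisfy
$$
\Bigl|\sum_{u=1}^M\e(f(m+qu))\Bigr|\ge\frac M{4A}.
$$
By Lemma~\ref{lem:cover}, the corresponding vectors $(q^if^{[i]}(m))_{i=1}^d$ lie in $A^{2s}N^{o(1)}$ $M$-boxes. Two vectors in one box give a collision, and the Cauchy inequality finishes the proof.
\end{proof}

Let $P=K^{1/d}/2$, and let $\cQ$ be the set of products of $d$ primes from $(P,2P]$. Then $\cQ\subseteq(2^{-d}K,K]$ and $\#\cQ=KN^{o(1)}$. Call $q\in\cQ$ \emph{rich} if, for some $q'\in\cQ$, the pair $(q,q')$ has collisions of two different types.

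\begin{lemma}\label{lem:rich}
All but $o(\#\cQ)$ elements of $\cQ$ are rich.
\end{lemma}

\begin{proof}
If $\cQ'$ is the set of the other elements, then
$$
\sum_{q,q'\in\cQ'}Z(q,q')\ll\frac NK\sum_{q,q'\le K}\gcd(q,q')\ll KN\log N.
$$
Lemma~\ref{lem:coll} and~\eqref{eq:param} give $\#\cQ'\le A^{s+1}N^{o(1)}\le KN^{-\delta+o(1)}$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\xi\in\R$, let $1\le b\le d$ be an integer, and let $W\le N^2$ and $\eta>0$ satisfy $2\eta WK<1$. Suppose that for every rich $q$ there is a positive integer $w\le W$ with $\|wq^b\xi\|\le\eta$. Then $\|w\xi\|\ll\eta K^{-b}$ for some positive integer $w\le W$.
\end{lemma}

\begin{proof}
We remove the prime factors of $q$ one at a time. Let $\zeta\in\R$ and $\eta'\le\eta$. Suppose that for a fixed positive proportion of the primes $p\in(P,2P]$ there are integers $a_p$ and $1\le w_p\le W$ with $|w_pp^b\zeta-a_p|\le\eta'$. For any two such primes,
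$$
|a_pw_{p'}(p')^b-a_{p'}w_pp^b|\le2\eta W(2P)^b\le2\eta WK<1.
$$
So all the fractions $a_p/(w_pp^b)$ equal a single reduced fraction $a/w$. As $w\le N^3$, only $O(1)$ of our primes divide $w$. For any other one we have $w\mid w_p$. Hence $w\le W$ and $|w\zeta-a|\le\eta'P^{-b}$.

Call a tuple $(p_1,\ldots,p_\nu)$ of primes from $(P,2P]$ \emph{good} if
$$
\|w(p_1\cdots p_\nu)^b\xi\|\le\eta P^{-b(d-\nu)}\quad\text{for some positive integer }w\le W.
$$
By Lemma~\ref{lem:rich}, at least half of the $d$-tuples are good. Suppose that a proportion $c$ of the $\nu$-tuples are good. Then a proportion at least $c/2$ of the $(\nu-1)$-tuples extend to a good tuple by a proportion at least $c/2$ of the primes. By the previous paragraph these $(\nu-1)$-tuples are good. Thus the empty tuple is good, and $P^d=2^{-d}K$.
\end{proof}

\subsection{Coefficients of high degree}

Let $\cH(j,B)$ be the statement that there is a positive integer $r\le N^B$ with
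$$
\|rx_i\|\le N^{B-i},\qquad j\le i\le d.
$$
The first lemma below adds one coefficient at the cost of increasing $B$. The second reduces $B$ again.

\begin{lemma}\label{lem:extend}
If $k\le j\le d$ and $0<B\le6$, then $\cH(j+1,B)$ implies $\cH(j,B+2)$.
\end{lemma}

\begin{proof}
Take $r$ from $\cH(j+1,B)$ and put $\xi=rx_j$. For $m\le N$ and $q\le K\le N/M$ we have, modulo $1$,
\begin{align*}
rq^jf^{[j]}(m)&\equiv q^j\xi+O(N^BM^{-j}),\\
rq^{j-1}f^{[j-1]}(m)&\equiv rq^{j-1}x_{j-1}+jq^{j-1}m\xi+O(N^BM^{1-j}).
\end{align*}
Let $q$ be rich, and let $(m_1,m_1')$ and $(m_2,m_2')$ be collisions for $(q,q')$ of types $t_1\ne t_2$. Put $X=jq^{j-1}\xi$ and $X'=j(q')^{j-1}\xi$. The collision conditions in degrees $j$ and $j-1$ give
$$
\|qX-q'X'\|\ll N^BM^{-j},\qquad\|(m_1-m_2)X-(m_1'-m_2')X'\|\ll N^BM^{1-j}.
$$
We eliminate $X'$ by the identity
$$
(t_1-t_2)X=q'\bigl((m_1-m_2)X-(m_1'-m_2')X'\bigr)-(m_1'-m_2')(qX-q'X'),
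$$
and obtain $\|j(t_1-t_2)q^{j-1}\xi\|\ll N^{B+1}M^{-j}$.

Apply Lemma~\ref{lem:descent} with $b=j-1$, $W=2dKN$ and $\eta\asymp N^{B+1}M^{-j}$. This is allowed, since $\eta\ll N^{-3}$ by~\eqref{eq:param}, and so $\eta WK\ll K^2/N^2=o(1)$. We get $w\le N^2$ with
$$
\|wrx_j\|\ll N^{B+1}M^{-j}K^{1-j}\ll KA^dN^{B+1-j}=o(N^{B+2-j}).
$$
The integer $wr$ now satisfies $\cH(j,B+2)$.
\end{proof}

\begin{lemma}\label{lem:reduce}
Suppose that $k\le j<d$ and that $\cH(j,8)$ holds. Then there are integers $1\le\ell\le K$ and $b_i$ with
$$
|x_i-b_i/\ell^2|\le N^{2-i},\qquad j<i\le d.
$$
In particular, $\cH(j+1,4)$ holds.
\end{lemma}

\begin{proof}
Choose $r\le N^8$ and integers $a_i$ with $|rx_i-a_i|\le N^{8-i}$ for $i\ge j$ and $\gcd(r,a_j,\ldots,a_d)=1$. Put
$$
F(n)=\sum_{i\ge j}a_in^i,\qquad G(n)=\sum_{i\ge j}(x_i-a_i/r)n^i.
$$
For $i\ge j$, $m\le N$ and $q\le K$, both $rq^i|G^{[i]}(m)|$ and $rM^{-i}$ are $O(N^8M^{-k})=o(1)$. Therefore every collision splits, for $j\le i\le d$, into the two conditions
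\begin{align}
|q^iG^{[i]}(m)-(q')^iG^{[i]}(m')|&\le M^{-i},\label{eq:real}\\
q^iF^{[i]}(m)-(q')^iF^{[i]}(m')&\equiv0\pmod r.\label{eq:rat}
\end{align}

\smallskip\noindent\emph{Step 1: the errors.}
Take $q,q'\in\cQ$ having collisions of types $t_1\ne t_2$. Call a polynomial \emph{small} if its coefficient of degree $i$ is $O(A^dN^{-i})$ for all $i\ge j$. By the real form of~\eqref{eq:shift}, this property is preserved by affine substitutions with slope $O(1)$ and shift $O(N)$.

The condition~\eqref{eq:real} bounds the coefficients of $G(m+qu)-G(m'+q'u)$ as a polynomial in $u$. Substitute $u=(n-m)/q$ and use $qM\asymp N/A$. We find that
$$
G(n)-G\bigl((q'n-t_\nu)/q\bigr),\qquad\nu=1,2,
$$
are small. Subtract these and substitute $n=(qz+t_1)/q'$. Then $G(z+h)-G(z)$ is small, where $h=(t_1-t_2)/q$ satisfies $1/K\le|h|\ll N$. By Lemma~\ref{lem:diff} and~\eqref{eq:param},
\begin{equation}\label{eq:errors}
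|x_i-a_i/r|\ll KA^dN^{1-i}=o(N^{2-i}),\qquad i>j.
\end{equation}

\smallskip\noindent\emph{Step 2: two congruences.}
Let $r_1$ be the least common denominator of the fractions $a_i/r$ with $i>j$. Let $r_0$ be the product of the distinct primes dividing $r_1$. Suppose that $q,q'\le K$ are coprime to $r$ and have collisions of types $t_1$ and $t_2$, possibly equal.

Starting from~\eqref{eq:rat}, make the substitutions of Step~1 in the ring $\Z/r\Z$. They show that all coefficients of degree at least $j$ of $F(z+h)-F(z)$ vanish modulo $r$, where $qh\equiv t_1-t_2\pmod r$. Lemma~\ref{lem:diff} gives $Cha_i\equiv0\pmod r$ for $i>j$, that is,
\begin{equation}\label{eq:types}
r_1\mid C(t_1-t_2).
\end{equation}

For a prime $p\mid r_0$, let $i$ be the largest index with $p\nmid a_i$. Then $F^{[i]}(m)\equiv a_i\pmod p$ for all $m$, and~\eqref{eq:rat} gives $q^i\equiv(q')^i\pmod p$. So $q'/q$ is confined to at most $d$ classes modulo each prime $p\mid r_0$, and hence to a fixed set of $N^{o(1)}$ classes modulo $r_0$.

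\smallskip\noindent\emph{Step 3: the denominator.}
Let $\cQ'$ be the set of primes in $(K/2,K]$ which do not divide $r$, so that $\#\cQ'=KN^{o(1)}$. For the pair $(q,q)$ the type $0$ always occurs, so~\eqref{eq:types} gives
$$
Z(q,q)\ll N(1+N/r_1).
$$
For $q\ne q'$ it gives
$$
Z(q,q')\ll(1+KN/r_1)N/K.
$$
Distinct pairs with $q\ne q'$ give distinct fractions $q'/q\in[1/2,2]$. Two such fractions in the same class modulo $r_0$ differ by at least $r_0/K^2$. So $Z(q,q')\ne0$ for at most $(1+K^2/r_0)N^{o(1)}$ of these pairs.

Insert these bounds in Lemma~\ref{lem:coll} and divide by $K^2N^2$. Using~\eqref{eq:param}, we obtain
$$
\frac{N^{2\delta}}{K^2}\le A^{-2s-2}\le\left(\frac1{KN}+\frac1{Kr_1}+\frac1{r_0r_1}\right)N^{o(1)}.
$$
Hence $r_1\le K$ or $r_0r_1\le K^2$. Let $\ell$ be the least positive integer with $r_1\mid\ell^2$. Since $\ell\le r_1$ and $\ell^2\le r_0r_1$, we have $\ell\le K$ in both cases. Together with~\eqref{eq:errors}, this proves the lemma.
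\end{proof}

The statement $\cH(d+1,4)$ is trivially true. For $k+2\le j\le d+1$ the last two lemmas give
$$
\cH(j,4)\ \Longrightarrow\ \cH(j-1,6)\ \Longrightarrow\ \cH(j-2,8)\ \Longrightarrow\ \cH(j-1,4).
$$
By downward induction, $\cH(k,8)$ holds. So Lemma~\ref{lem:reduce} yields
\begin{equation}\label{eq:top}
x_i=b_i/\ell^2+\beta_i,\quad|\beta_i|\le N^{2-i}\quad(k<i\le d),\qquad\ell\le N^{1-10/k}.
\end{equation}

\subsection{Concluding the proof}

By repeated halving we find nested intervals $I_\nu=(m_\nu,m_\nu+L_\nu]$ with integer endpoints such that $I_0=(0,N]$, $L_\nu\asymp2^{-\nu}N$ and
$$
\Bigl|\sum_{n\in I_\nu}\e(f(n))\Bigr|\ge L_\nu/A.
$$
We first show that $f$ is major on one of these intervals, and then return to $I_0$.

Choose $\nu$ with $L=L_\nu\asymp N^{1-3/k}$. Put $G(n)=\sum_{i>k}\beta_in^i$ and
$$
\widetilde f(n)=f(m_\nu+n)-\sum_{i>k}G^{[i]}(m_\nu)n^i.
$$
By~\eqref{eq:top}, the coefficients of $\widetilde f$ of degree above $k$ lie in $\ell^{-2}\Z$, and
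\begin{equation}\label{eq:tiny}
G^{[i]}(m_\nu)\ll N^{2-i}\ll N^{-1}L^{-i},\qquad i>k.
\end{equation}
Hence $|\sum_{n\le L}\e(\widetilde f(n))|\ge L/(2A)$.

Let $V=\lceil18A^2\rceil$. As $\ell A^4=o(L)$, we have
$$
\Bigl|\sum_{n\le L}\sum_{v\le V}\e(\widetilde f(n+\ell v))\Bigr|\ge\frac{LV}{3A}.
$$
Apply the Cauchy inequality in $n$, discard the diagonal terms and shift $n$. This gives $1\le v\le V$ such that the polynomial
$$
g(n)=\widetilde f(n+\ell v)-\widetilde f(n)=\sum_lc_ln^l
$$
satisfies $|\sum_{n\le L}\e(g(n))|\ge L/(20A^2)$.

We have $\ell c_l\in\Z$ for $l>k$. Also, since $\theta<2/d^2$ and $k^3\le d^2$,
$$
\ell A^{2k(k-1)}\le N^{1-10/k+4k^2/d^2}\le N^{1-6/k}.
$$
So Lemma~\ref{lem:transl}, applied with length $L$, shows that $g$ is $L$-major. Lemma~\ref{lem:major} then gives $w\le A^{2d}N^{o(1)}$ with $\|wc_l\|\le A^{2d}L^{-l}N^{o(1)}$ for $l\ge1$.

Put $r=Cw\ell v$. Then $r\le\ell A^{2d+2}N^{o(1)}\le N$, and Lemma~\ref{lem:diff} and~\eqref{eq:tiny} give
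$$
\|rf^{[j]}(m_\nu)\|\le A^{2d}L^{1-j}N^{o(1)},\qquad j=2,\ldots,d.
$$
Now choose $\mu>\nu$ with $L_\mu\asymp LA^{-3d}$. Since $k\ge11$ and $d\ge37$, we have $L_\mu\ge N^{1/2}$. By~\eqref{eq:shift},
$$
\|rf^{[j]}(m_\mu)\|\le A^{2d}L^{1-j}N^{o(1)}=o(L_\mu^{1-j}),\qquad j=2,\ldots,d.
$$
Moreover $r/L_\mu\le A^{5d+2}N^{-7/k+o(1)}=o(1)$, because $(5d+2)\theta<10/d<7/k$. Thus $f(m_\mu+n)$ is $L_\mu$-major.

Finally, suppose that $f(m_\lambda+n)$ is $L_\lambda$-major for some $1\le\lambda\le\mu$. Lemma~\ref{lem:major} and~\eqref{eq:shift} give, uniformly in $\lambda$, an integer $r'\le A^dN^{o(1)}$ with
$$
\|r'f^{[j]}(m_{\lambda-1})\|\le A^dL_{\lambda-1}^{-j}N^{o(1)},\qquad j=1,\ldots,d.
$$
Since $A^d\le N^{2/d}$ and $L_{\lambda-1}\ge N^{1/2}$, the polynomial $f(m_{\lambda-1}+n)$ is $L_{\lambda-1}$-major. The definition of a major polynomial involves only a fixed constant, so no loss accumulates in this induction. At $\lambda=0$ we conclude that $f$ is $N$-major, which proves Theorem~\ref{thm:inverse}.

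\end{document}
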